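\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\F}{\mathbf F}
\newcommand{\CC}{\mathbf C}
\newcommand{\D}{\mathbf D}
\newcommand{\m}{\mathfrak m}
\newcommand{\dN}{\breve N}
\newcommand{\dT}{\breve T}
\newcommand{\dZ}{\breve Z}
\newcommand{\dS}{\breve S}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\PU}{PU}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\DI}{DI}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\diag}{diag}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[equation]{Example}
\newtheorem*{defn}{Definition}

\title{Cayley transforms and flag varieties of $p$-compact groups}
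\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In a compact connected Lie group, the normalizer of a maximal torus contains a conjugate of every finite $p$-subgroup, but it does not see all conjugations between such subgroups. We show that the missing ones are generated by a single operation, the discrete Fourier transform in a product of copies of $\SU(p)$, and that the same is true in every connected $p$-compact group. The operation is given by a formula in the root datum. This answers a question of Grodal, and it yields one description of the fusion system, the classifying space and its mod-$p$ cohomology for all types and all primes. We also prove a form of Bott's theorem for $H$-spaces. It shows without the classification that the flag variety of a $p$-compact group has torsion free cohomology, which answers a question of Bauer and Castellana.
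\end{abstract}

\maketitle

\section{Introduction}

Let $N$ be the normalizer of a maximal torus $T$ in a compact connected Lie group $G$. Every finite $p$-subgroup of $G$ is conjugate into $N$, and subsets of $T$ which are conjugate in $G$ are conjugate in $N$. The second statement fails for subgroups of $N$, as the following classical example shows. Let $\zeta=e^{2\pi i/p}$, let $\bar\Gamma\cong(\Z/p)^2$ be the subgroup of $\PU(p)$ generated by $\diag(1,\zeta,\dots,\zeta^{p-1})$ and the cyclic shift $\gamma$, and let $\Gamma$ be its preimage in $\SU(p)$. Let $F\in\SU(p)$ be a scalar multiple of the Fourier matrix $(\zeta^{ij})$. Then $F$ normalizes $\Gamma$ and diagonalizes $\gamma$, which no monomial matrix does. For $p=2$ this is the Cayley transform, familiar from the classification of Cartan subalgebras of real Lie algebras \cite{Kostant,Sugiura}.

Our main result says that this example accounts for all $p$-fusion, in Lie groups and in the $p$-compact groups of Dwyer and Wilkerson \cite{DW94} alike.

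\begin{thm}\label{main}
Let $G$ be a connected $p$-compact group with discrete maximal torus normalizer $\dN$, and let $P$ be a finite $p$-group. Two homomorphisms $P\to\dN$ are conjugate in $G$ if and only if one is obtained from the other by a finite sequence of conjugations in $\dN$ and Cayley transforms.
\end{thm}

Here \emph{conjugate in $G$} means that the two maps $BP\to BG$ are homotopic. For a Lie group this is conjugacy in the usual sense \cite{DZ}. Every map $BP\to BG$ comes from a homomorphism to $\dN$, so the theorem computes $[BP,BG]$.

We now define the Cayley transforms. Recall that $G$ has a root datum $\D=(W,L,\{\Z_pb_\sigma\})$, in which $L=\pi_1T$ and each reflection of the Weyl group $W$ is written as $\sigma(x)=x+\beta_\sigma(x)b_\sigma$. Let $L_0\subseteq L$ be the span of the coroots $b_\sigma$. The group $\dN$ is an extension of $W$ by $\dT=L\otimes\Z/p^\infty$. It is the semidirect product if $p$ is odd \cite{Andersen}. If $p=2$ it contains \emph{root subgroups} $\dN_\sigma$, which are extensions of $\langle\sigma\rangle$ by $(1-\sigma)\dT$, and both $\dN$ and the $\dN_\sigma$ are given by an explicit construction from $\D$; see \cite{DW05} and \cite[Thm.~3.2]{AG08}. For a finite subgroup $A\le\dT$, consider the reflections whose roots vanish on $A$. Let $W_A$ be the group they generate, $\dN_A\le\dN$ its preimage, and $\dZ_A\le\dT$ the common kernel of their roots.

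Let $\bar M\le\PU(p)$ be the image of the group of monomial matrices whose nonzero entries are $p$-power roots of unity, and let $M$ be its preimage in $\SU(p)$. Write $\bar\Delta$ and $\Delta$ for their diagonal subgroups. The group $\bar M\wr\Sigma_k$ acts on $\SU(p)^k$, preserving $M^k$. Put $F_k=(F,\dots,F)\in\SU(p)^k$.

\begin{defn}
Assume first that $L/L_0$ is torsion free. A \emph{frame} is a homomorphism $\iota\colon M^k\to\dN_A$, for some $A$ and some $k\ge1$, which induces an isomorphism $\bar M^k\cong\dN_A/\dZ_A$. If $p=2$ we also require that each factor be mapped into a root subgroup. Let $\dN(\iota)$ be the group of all $n\in\dN$ for which there is an $\alpha_n\in\bar M\wr\Sigma_k$ with
\[
n\,\iota(m)\,n^{-1}=\iota(\alpha_n(m))\qquad\text{for all }m\in M^k.
\]
The element $\alpha_n$ is unique (Lemma~\ref{frames}). Let $U_\iota=\{n\in \dN(\iota)\mid\alpha_n\in\bar\Gamma\wr\Sigma_k\}$. The \emph{Cayley transform} of $\iota$ is the map
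\begin{equation}\label{cayley}
\varphi_\iota\colon U_\iota\to U_\iota,\qquad
\varphi_\iota(n)=\iota\bigl(F_k^{-1}\,\alpha_n(F_k)\bigr)\,n.
\end{equation}
It applies to any $\rho\colon P\to\dN$ with image in $U_\iota$ and turns it into $\varphi_\iota\circ\rho$.
\end{defn}

The function $n\mapsto F_k^{-1}\alpha_n(F_k)$ is a cocycle with values in $\Gamma^k$, so $\varphi_\iota$ is a homomorphism. Its fourth power is the identity because $F^4$ is scalar.

A general $G$ is the quotient of a group $G'$ with lattice $L_0\oplus L^W$ by the finite central subgroup $C=L/(L_0\oplus L^W)$ \cite{MN,DW09}. Then $\dN=\dN'/C$. The Cayley transforms of $\dN'$ fix $C$ pointwise, and we define those of $\dN$ to be the induced automorphisms of the groups $U_\iota/C$. Homomorphisms related as in Theorem~\ref{main} will be called \emph{Cayley equivalent}. This relation depends only on $\D$.

Connected $p$-compact groups are classified by their root data \cite{AGMV,AG09}, but they have been constructed by several different methods: Lie theory, homotopy colimits for the exotic groups at odd primes, and a separate argument for $\DI(4)$. Grodal \cite[\S2.1]{Grodal} observes that the first step towards a general construction would be to describe the $p$-fusion from the root datum alone, and names $E_8$ at the prime $2$ as a test case. Theorem~\ref{main} provides this description. Let $\dS\le\dN$ be the preimage of a Sylow $p$-subgroup of $W$. Let $\mathcal F(\D)$ be the category of subgroups of $\dS$ and those injective homomorphisms whose restriction to each finite subgroup is Cayley equivalent to the inclusion.

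\begin{corollary}\label{construction}
Let $G$ be a connected $p$-compact group with root datum $\D$.
\begin{enumerate}
\item $\mathcal F(\D)$ is the fusion system of $G$. In particular it is saturated, and its classifying space is $BG$.
\item Restriction to $\dN$ identifies $H^*(BG;\F_p)$ with the ring of those classes in $H^*(\dN;\F_p)$ whose restriction to the domain of each Cayley transform is invariant under that transform.
\end{enumerate}
\end{corollary}

Our proofs use the classification only for $\PU(p)$, so the corollary implies again that $G$ is determined by $\D$. We do not reprove that every root datum belongs to some $G$. Given that fact, the corollary constructs all connected $p$-compact groups by the same recipe.

Special cases of Theorem~\ref{main} are implicit in earlier work. For groups whose Weyl group has Sylow subgroups of order $p$, see \cite{Aguade,OR,BCGLS}. At the prime $2$, commuting fundamental subgroups are central to Aschbacher's characterization of Chevalley groups \cite{Aschbacher} and to the amalgam of \cite{AC} for the fusion systems related to $\DI(4)$. Our induction over centralizers, and the device of joining two commuting elements through a third one, are adapted from \cite{AGMV,AG09}.

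\bigskip

Theorem~\ref{main} will follow from a statement about the homotopy fixed points of $G/N$. Our second result concerns the flag variety $G/T$ itself. Bott \cite{Bott} proved by Morse theory that its cohomology is torsion free when $G$ is a Lie group. For $p$-compact groups this has been known only by inspection of the classification \cite[Thm.~1.5]{AGMV}, \cite{AG09}, and Bauer and Castellana \cite{BC} ask for a direct argument. It turns out that not even associativity is needed.

Let $G$ be a connected $H$-space and $T=(S^1)^r$. An \emph{action of $T$ on $G$ by left translations} is a $T$-space $Y$ with a $T$-map $Y\times G\to Y$, the action on the factor $G$ being trivial, which restricts to a weak equivalence $\{y\}\times G\to Y$. We write $G/T$ for the Borel construction $Y_{hT}$, and $P_X(q)$ for the mod-$p$ Poincar\'e series of a space $X$.

\begin{thm}\label{bott}
Let $G$ be a connected $H$-space such that $H^*(G;\F_p)$ is finite and has exactly $r$ algebra generators of odd degree, in degrees $2n_1-1,\dots,2n_r-1$. Let a torus $T$ of rank $r$ act on $G$ by left translations, with $H^*(G/T;\F_p)$ finite. Then $H^*(G/T;\F_p)$ is concentrated in even degrees,
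\begin{equation}\label{poincare}
P_{G/T}(q)=P_G(q)\prod_{j=1}^r\frac{1-q^{2n_j}}{(1-q^2)(1+q^{2n_j-1})},
\end{equation}
and the kernel of $H^*(BT;\F_p)\to H^*(G/T;\F_p)$ is generated by a regular sequence with degrees $2n_1,\dots,2n_r$.

The hypotheses hold for a maximal torus of a connected $p$-compact group. In that case $H^*(G/T;\Z_p)$ is therefore free and concentrated in even degrees.
\end{thm}

For Lie groups, the description of the kernel is due to Kac \cite{Kac}, who starts from the Schubert decomposition. The rational analogue of the theorem is Halperin's result on elliptic spaces of homotopy Euler characteristic zero \cite{Halperin}.

\section{Invariant maximal tori}

\subsection{Actions and centralizers}

Lie groups are tacitly $p$-completed when we treat them as $p$-compact groups, and all actions and diagrams are homotopy coherent. The identity component of $X$ is $X_0$. We use the following standard facts about a $p$-compact group $X$ and a connected $p$-compact group $G$.
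\begin{itemize}
\item[(a)] The centralizer of a homomorphism from a finite $p$-group to $X$ is a $p$-compact subgroup of $X$. The homomorphism is conjugate into the discrete $p$-normalizer $\dS$ of a maximal torus, and $\dS\to\pi_0X$ is onto. A homomorphism $\Z/p\to G$ is conjugate into $\dT$ \cite{DW94,DWcenter}.
\item[(b)] For finite $A\le\dT$, the group $C_G(A)_0$ has maximal torus $T$, discrete normalizer $\dN_A$ and discrete center $\dZ_A$. The group $\bar G=G/Z(G)$ is center free and has the same Weyl group and roots as $G$. The identity component of $\Aut(BG)$ is $BZ(G)$ \cite{DWcenter}, \cite[\S8]{AG09}.
\item[(c)] If $G$ is center free and its Weyl group is of type $A_{p-1}^k$, then $G\cong\PU(p)^k$ \cite{DWsplit,DMW,BV}.
\end{itemize}

Two constructions will be needed in families. First, $B\bar G$ is the Borel construction for the action of the identity component of $\Aut(BG)$ on $BG$, so $BG\to B\bar G$ is natural in equivalences. Second, the moduli space of unpointed maximal tori $BT'\to BG$ is $BW$, and $BN=BN(G)$ is the total space of the tautological fibration over it. Thus $BN(G)\to BG$ is natural in monomorphisms of maximal rank, and its fiber $G/N$ is the space of pointed maximal tori. Pulling back maximal tori from $\bar G$ gives, by (b), a natural equivalence
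\begin{equation}\label{pullback}
BN(G)\simeq BG\times_{B\bar G}BN(\bar G).
\end{equation}

Let $P$ be a finite $p$-group. An \emph{action} of $P$ on $G$ is a pointed action on $BG$, that is, a fibration $B(G\rtimes P)\to BP$ with fiber $BG$ and a section. A map $f\colon BP\to BG$ defines an \emph{inner} action, given by the section $(f,\mathrm{id})$ of $BG\times BP$. An \emph{invariant torus} is a point of $(G/N)^{hP}$. Equivalently, it is an equivariant homomorphism $T'\to G$ which is a maximal torus. For an inner action it is a lift of $f$ to $BN$, and so it determines a homomorphism $P\to\dN$ up to conjugacy.

By (a), applied to $G\rtimes P$, invariant tori exist and $G^{hP}$ is a $p$-compact subgroup of $G$. A \emph{fixed element} is a nontrivial homomorphism $t\colon\Z/p\to G^{hP}$. The subgroup $C_G(t)_0$ then has maximal rank and inherits an action. Every invariant torus $T'\ne1$ contains a fixed element $t$, because $P$ fixes a nonzero vector of $\pi_1T'/p$. Then $T'=C_{T'}(t)$ factors equivariantly through $C_G(t)_0$.

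\subsection{Commuting pairs with finite centralizer}

The next lemma is a form of Borel's formula, and its proof is the usual one by Euler classes; compare \cite{AP}. Cohomology has coefficients in $\F_p$.

\begin{lemma}\label{borel}
Let $E=(\Z/p)^2\to G$ be a homomorphism with $C_G(E)_0=1$. Then $\dim G=\sum_\ell\dim C_G(\ell)$, where $\ell$ runs over the $p+1$ subgroups of order $p$.
\end{lemma}

\begin{proof}
For $V\le E$ put $d_V=\dim C_G(V)$. The group $E$ acts on $C_G(V)=G^{hV}$, fixing the base point $i$, and $C_G(V)_0$ satisfies Poincar\'e duality. Hence we have an $H^*(BE)$-linear integration map $\int_V\colon H_E^*(G^{hV})\to H^*(BE)$ over the identity component, and a Gysin class $u_V=i_!1$ of degree $d_V$, with
\[
\textstyle\int_Vu_V=1,\qquad u_V\,x=u_V\,i^*x\quad\text{for all }x\in H^*_E(G^{hV}).
\]
Put $e_V=i^*u_V$, and omit the subscript when $V=1$.

Modulo nilpotents, $H^*(BE)$ is the ring of polynomial functions on $E$. Let $a_\ell$ be a linear form with kernel $\ell$. By the localization theorem for homotopy fixed points \cite{DW91}, \cite[\S4]{DW94}, the map $H_E^*(G)\to H_E^*(G^{hV})$ becomes an isomorphism when the linear forms which do not vanish on $V$ are inverted. In this localization $u\,e_V=u\,u_V=\pm u_V\,e$. Applying $\int$ and $\int_V$, we see that $e$ and $e_V$ divide each other there.

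For $V=E$ we have $e_E=1$. So modulo nilpotents $e$ is a nonzero multiple of a product $\prod a_\ell^{m_\ell}$. For $V=\ell$, the class $e_\ell$ comes from $H^*(B(E/\ell))$, so it is a nonzero multiple of $a_\ell^{m_\ell}$. Now compare degrees.
\end{proof}

For Lie groups, the following is the known classification of commuting pairs of rank zero \cite{BFM}.

\begin{prop}\label{pairs}
Let $G\ne1$ be connected and center free. If there is a homomorphism $E=(\Z/p)^2\to G$ with $C_G(E)_0=1$, then $G\cong\PU(p)^k$ for some $k$.
\end{prop}

\begin{proof}
We first show that $H=C_G(\ell)_0$ is a torus for each $\ell$. Write $E=\ell\times\langle x\rangle$ and choose an $x$-invariant torus of $H$. Then $x$ acts on its rational lattice $V$ by an element $w$ normalizing $W_H$, and $w^p=1$. The space $H^{h\langle x\rangle}$ is a nonempty finite set. By \cite[Thm.~4.7]{DW94}, the Lefschetz number of $x$ on $H$ is therefore nonzero. This number is the determinant of $1-w$ on the indecomposables of $\Q_p[V]^{W_H}$. So $w$ fixes only the origin of the variety $V/W_H$, and no element of the coset $W_Hw$ fixes a nonzero vector of $V$.

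Suppose that $W_H$ contains a reflection $s$. If $p=2$, then $w=-1$ and $sw$ fixes the coroot of $s$, which is impossible. If $p$ is odd, the $p$-part of $sw$ lies in $W_Hw$ and so has no fixed vector. It makes $V$ a sum of vector spaces over fields $\Q_p(\mu_{p^i})$ with $i\ge1$, on each of which $sw$ acts linearly. Thus $\det(sw)$ is a product of norms of units from these fields, and is congruent to $1$ modulo $p$. But $\det(sw)=\det s$ is a nontrivial root of unity in $\Z_p$. This contradiction shows that $H$ is a torus.

So $H$ is a maximal torus of $G$, and $w\in W$ is an element of order $p$ without fixed vectors. The rank of $G$ is then $r=k(p-1)$, where $k$ is the multiplicity of each primitive $p$th root of unity $\zeta$ as an eigenvalue of $w$. The Galois conjugates of the $\zeta$-eigenspace span the whole space, so this eigenspace lies in no reflecting hyperplane. Thus $w$ is a regular element. By \cite[Thm.~4.2]{Springer}, its eigenvalues are $\zeta^{1-d_1},\dots,\zeta^{1-d_r}$, where the $d_j$ are the degrees of $W$. Hence each nonzero residue modulo $p$ occurs $k$ times among the numbers $d_j-1$.

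On the other hand, Lemma~\ref{borel} gives $\sum(2d_j-1)=\dim G=(p+1)r$, that is,
\[
\sum_j(d_j-1)=k\,\bigl(1+2+\dots+(p-1)\bigr).
\]
The degrees are therefore $2,\dots,p$, each $k$ times. By Springer's theorem again, these values occur equally often in each irreducible factor of $W$. An irreducible factor has at most one quadratic invariant, so its degrees are exactly $2,\dots,p$. Having a quadratic invariant, it is a Coxeter group, and so it is $\Sigma_p$. Now apply (c).
\end{proof}

\subsection{Connecting invariant tori}

A \emph{Cayley subgroup} of $G$ is a monomorphism $H\to G$ which is equivalent to $C_G(A)_0\to G$ for some finite $A\le\dT$ and satisfies $\bar H\cong\PU(p)^k$ for some $k\ge0$.

A Cayley subgroup of $C_G(A)_0$ is one of $G$, since an iterated centralizer is a centralizer. The preimage of a Cayley subgroup $C_{\bar G}(\bar A)_0$ of $\bar G$ is also one of $G$. Indeed, if $A\le\dT$ is finite and maps onto $\bar A$, then $C_G(A)_0$ maps monomorphically to this preimage. Both groups are connected, and they have the same dimension by (b), so the map is an isomorphism.

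Call two invariant tori \emph{adjacent} if they factor equivariantly through the same equivariant homomorphism $H\to G$, where $H$ is a Cayley subgroup with some action of $P$.

\begin{thm}\label{connect}
Let a finite $p$-group $P$ act on a connected $p$-compact group $G$. Then any two invariant tori are joined by a finite chain of adjacent ones.
\end{thm}

\begin{proof}
We use induction on $\dim G$. By \eqref{pullback} and the remarks above, we may assume that $G$ is center free. If $G\cong\PU(p)^k$ with $k\ge0$, all invariant tori are adjacent, so we exclude this case.

For a fixed element $t$, the group $C_G(t)_0$ has smaller dimension than $G$. Its invariant tori therefore lie in a single class $[t]$ of the equivalence relation generated by adjacency in $G$. Every class is of this form, and $[t]$ depends only on the pointed homotopy class of $t\colon B\Z/p\to B(G^{hP})$. Let $z$ be a central element of order $p$ in the discrete $p$-normalizer of $G^{hP}$. By (a), each $t$ is pointed homotopic to an element of that group. So $t$ and $z$ are the restrictions of a homomorphism $E=(\Z/p)^2\to G^{hP}$. We show that $[t]=[z]$.

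By Proposition~\ref{pairs}, the group $C_G(E)_0$ is nontrivial. It carries an action of $P$, so it has a fixed element $\eta$. We may regard $\eta$ as a fixed element of the connected group $H=C_G(t)_0$, and of $G$. The group $C_H(\eta)_0$ has maximal rank, and its inclusion in $G$ factors equivariantly through both $C_G(t)_0$ and $C_G(\eta)_0$. An invariant torus of $C_H(\eta)_0$ thus shows that $[t]=[\eta]$. In the same way $[z]=[\eta]$.
\end{proof}

\section{Fusion from the root datum}

Until the last step of the proof of Theorem~\ref{main}, we assume that $L/L_0$ is torsion free.

\subsection{Frames and Cayley subgroups}

Let $\mathcal A$ be the space of pointed self-equivalences of the pair consisting of $B\SU(p)^k$ and its diagonal torus. It is the fiber of $\Aut_*(B\SU(p)^k)\to\SU(p)^k/N$. By \cite{JMO}, the identity component of $\Aut_*(B\SU(p)^k)$ is $\PU(p)^k$, and the other components are represented by unstable Adams operations on the factors and permutations of the factors. Hence the identity component of $\mathcal A$ is the diagonal torus of $\PU(p)^k$, and
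\begin{equation}\label{aut}
\pi_0\mathcal A=(\Z_p^\times\cdot\Sigma_p)\wr\Sigma_k.
\end{equation}
This is the full normalizer of the Weyl group in $\Aut(\bar\Delta^k)$. The components of $\mathcal A$ indexed by $\Sigma_p\wr\Sigma_k$ have discrete approximation $\bar M\wr\Sigma_k$, acting by Lie group automorphisms.

Let $H=C_G(A)_0$ be a Cayley subgroup with $k\ge1$, and let $\tilde H\cong\SU(p)^k$ be its universal cover. By \eqref{pullback} there are natural maps
\begin{equation}\label{normalizers}
BN(\tilde H)\to BN(H)\to BN(G).
\end{equation}
An identification of $\tilde H$ and its torus with $\SU(p)^k$ and the diagonal torus thus gives a homomorphism $M^k\to\dN_A$, well defined up to conjugation by $\dT$. We call the homomorphisms obtained in this way \emph{geometric}.

\begin{lemma}\label{frames}
\begin{enumerate}
\item The frames are exactly the geometric homomorphisms.
\item The restriction of a frame to a nonempty set of factors is a frame.
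\item If $\iota$ is a frame and $\iota\circ\alpha=\iota$ with $\alpha\in\bar M\wr\Sigma_k$, then $\alpha=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) A geometric homomorphism induces an isomorphism of $\bar M^k$ with the discrete normalizer $\dN_A/\dZ_A$ of $\bar H$. For $p=2$, the root subgroup $\dN_\sigma$ consists of the elements which centralize the maximal subtorus fixed by $\sigma$ and are conjugate into $(1-\sigma)\dT$ within its centralizer \cite[\S3]{AG08}. The factor $\SU(2)$ of $\tilde H$ belonging to $\sigma$ centralizes this subtorus, and each element of $M$ is diagonalizable in $\SU(2)$. So geometric homomorphisms are frames.

Conversely, let $\iota\colon M^k\to\dN_A$ be a frame. By (b) and (c), the group $C_G(A)_0$ is a Cayley subgroup, so there is a geometric $\iota_0\colon M^k\to\dN_A$. By \eqref{aut} we can choose $\iota_0$ to agree with $\iota$ on $\Delta^k$ modulo $\dZ_A$. The two maps then agree on Weyl groups. Their difference $\Delta^k\to\dZ_A$ is $\Sigma_p^k$-invariant, and hence trivial.

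Choose elements $m_j\in M^k$ over the simple transpositions, of order two if $p$ is odd, and let $\sigma_j\in W$ be the corresponding reflections. Then $\iota(m_j)\iota_0(m_j)^{-1}$ lies in $(1-\sigma_j)\dT$. For odd $p$ this holds because it is inverted by $\sigma_j$, and for $p=2$ because it lies in $\dN_{\sigma_j}\cap\dT$. The roots $\beta_{\sigma_j}$ are linearly independent, so $\dT\to\prod_j(1-\sigma_j)\dT$ is onto. Thus $\iota$ and $\iota_0$ are conjugate under $\dT$.

(2) Enlarge $A$ by the image of the $p^n$-torsion of $\Delta$ in each omitted factor, for large $n$. The roots of $H$ vanishing on the new group are those of the remaining factors. Modulo $\dZ_A$, their common kernel is the product of the omitted copies of $\bar\Delta$.

(3) For odd $p$, the group $\bar M\wr\Sigma_k$ acts faithfully on $\bar M^k$. For $p=2$, the element $\alpha$ preserves each factor, and $\bar M$ acts faithfully on $M$. So it suffices to show that $\iota$ is injective on each factor. The image of $-1\in M$ is the square of an element of $\dN_\sigma\setminus\dT$, which is the class of $b_\sigma/2$ in $\dT$ \cite[\S3]{AG08}. We must therefore show that the set $\Theta$ of reflections with $b_\sigma\in2L$ is empty.

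A finite subgroup of $\GL(L)$ acting trivially on $L/2$ is elementary abelian. So distinct reflections $\sigma,\tau$ which are trivial modulo $2$ commute and satisfy $\beta_\sigma(b_\tau)=0$. The form $\lambda=\sum_{\sigma\in\Theta}\beta_\sigma\colon L\to\F_2$ is $W$-invariant. It vanishes on every coroot $b_\tau$: by invariance if $\beta_\tau$ is nonzero modulo $2$, and by the orthogonality just noted otherwise. If $\sigma\in\Theta$, then $b_\sigma/2\in L_0$ because $L/L_0$ is torsion free. But $\lambda(b_\sigma/2)=1$, a contradiction.
\end{proof}

A homomorphism $\rho\colon P\to\dN$ defines an inner action on $G$ for which $T$ is invariant. If $\rho(P)\le\dN(\iota)$, we write $\alpha_x$ for $\alpha_{\rho(x)}$, and we let $P$ act on $\SU(p)^k$ by these automorphisms.

\begin{lemma}\label{linear}
Let $P$ act on $G$ through $\rho\colon P\to\dN$. Suppose that $T\to G$ factors equivariantly through a Cayley subgroup $H=C_G(A)_0$ with $k\ge1$.
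\begin{enumerate}
\item There is a frame $\iota\colon M^k\to\dN_A$ for which $P$ acts on $\dT/\dZ_A\cong\bar\Delta^k$ through $\Sigma_p\wr\Sigma_k$.
\item For every such frame, $\rho(P)\le\dN(\iota)$. Moreover, $\tilde H$ and its torus can be identified equivariantly with $\SU(p)^k$ and the diagonal torus, in such a way that the map $BN(\tilde H)_{hP}\to BN(G)$ given by \eqref{normalizers} is induced by
\[
j\colon M^k\rtimes P\to\dN,\qquad j(m,x)=\iota(m)\rho(x).
\]
In particular, $B(M^k\rtimes P)\to BG$ extends over $B(\SU(p)^k\rtimes P)$.
\end{enumerate}
\end{lemma}

\begin{proof}
A frame comes from an identification $\tilde H\cong\SU(p)^k$, under which the action becomes a map $BP\to B\mathcal A$. The quotient of \eqref{aut} by the Weyl group is $O\wr\Sigma_k$, where $O=\Z_p^\times$ for odd $p$ and $O=\Z_2^\times/\{\pm1\}$ for $p=2$. As $O$ has no element of order $p$, every finite $p$-subgroup of $O\wr\Sigma_k$ is conjugate into $\Sigma_k$. This proves (1).

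For a frame as in (1), the map $BP\to B\mathcal A$ comes from a homomorphism $\alpha'\colon P\to\bar M\wr\Sigma_k$. Passing to homotopy orbits and discrete approximations in \eqref{normalizers}, we obtain $j\colon M^k\rtimes_{\alpha'}P\to\dN$. Its restrictions to $P$ and to $M^k$ are $\dT$-conjugate to $\rho$ and to $\iota$. Conjugate $j$ so that $j|_P=\rho$. Since $\dT=\iota(\Delta^k)\dZ_A$ and $\dZ_A$ centralizes $\dN_A$, the maps $j|_{M^k}$ and $\iota$ differ by conjugation with an element of $\Delta^k$. After changing the identification and $\alpha'$ by this element, $j|_{M^k}=\iota$. As $j$ is a homomorphism, $\rho(P)\le\dN(\iota)$, and $\alpha'(x)=\alpha_x$ by Lemma~\ref{frames}(3). The extension is the map $(B\tilde H)_{hP}\to BG$.
\end{proof}

\subsection{Generation by the Fourier matrix}

One step of linear algebra remains. For $\rho\colon P\to\dN(\iota)$ and a cocycle $c\colon P\to M^k$, let $\rho_c$ be the homomorphism $x\mapsto\iota(c(x))\rho(x)$. Its image again lies in $\dN(\iota)$, and cohomologous cocycles give conjugate homomorphisms.

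\begin{lemma}\label{fourier}
If $c$ is a coboundary in $\SU(p)^k$, then $\rho_c$ is Cayley equivalent to $\rho$.
\end{lemma}

\begin{proof}
By Lemma~\ref{frames}(2) we may treat one $P$-orbit of factors at a time, so assume that $P$ permutes the factors transitively. Let $P_1$ be the stabilizer of the first factor, and let $Q\le\bar M$ be the group of automorphisms which $P_1$ induces on it. By Shapiro's lemma, the classes of the cocycles in question form the kernel of
\[
H^1(P_1;M)\to H^1(P_1;\SU(p)).
\]
The quotient of the diagonal torus by $\Delta$ is uniquely $p$-divisible, so we may replace $M$ here by the full monomial subgroup of $\SU(p)$. The kernel is then the set of $Q$-invariant decompositions of $\CC^p$ into $p$ orthogonal lines, modulo the action of $\SU(p)^Q$. The coordinate decomposition $\mathcal L$ corresponds to $\rho$, and $g\mathcal L$ corresponds to the cocycle $x\mapsto g^{-1}\alpha_x(g)$ on $P_1$. Replacing $\rho$ by some $\rho_c$ amounts to a change of basis, which makes any given invariant decomposition the coordinate one. Note that the $p$-group $Q$ either fixes each line of an invariant decomposition or permutes the lines transitively.

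\emph{Claim. Let $\mathcal L\ne\mathcal L'$ be invariant decompositions. Suppose that $Q$ is transitive on $\mathcal L$, and that the kernel $Q'$ of its action on $\mathcal L'$ is nontrivial. Then the corresponding homomorphisms are Cayley equivalent.}

We take $\mathcal L$ to be the coordinate decomposition and let $Q''=Q\cap\bar\Delta$. The preimage of $Q'\cap Q''$ in $\SU(p)$ acts on the coordinate lines by $p$ characters. These are permuted transitively by $Q$, so they are all distinct or all equal. If they were distinct, we would have $\mathcal L'=\mathcal L$. Hence $Q'\cap Q''=1$. It follows that $Q=Q''\times Q'$, and that $Q'$ is generated by an element lying over a $p$-cycle.

Since $1-\gamma$ is surjective on $\bar\Delta$, all such elements are conjugate in $\bar M$. So after conjugating $\rho$ we may assume that $Q'=\langle\gamma\rangle$. Then $\mathcal L'=F\mathcal L$. Also $Q\le\bar\Gamma$, because $Q''$ commutes with $\gamma$. By transitivity, a further conjugation in the other factors moves all $\alpha_x$ into $Q\wr\Sigma_k$. Now $\rho(P)\le U_\iota$, and by \eqref{cayley} the homomorphism $\varphi_\iota\circ\rho$ corresponds to $F\mathcal L$. This proves the claim.

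Suppose that $Q$ fixes each line of some decomposition. All decompositions with this property refine the isotypic decomposition of $\CC^p$ under the preimage of $Q$, so they form one $\SU(p)^Q$-orbit. The claim joins every other invariant decomposition to them. If there is no such decomposition, then $Q$ is not cyclic. It then acts transitively, with nontrivial kernel, on every invariant decomposition, and the claim applies to any two of them.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{main}]
Let $\iota\colon M^k\to\dN_A$ be a frame with $\rho(P)\le U_\iota$. Then $\rho(P)$ normalizes $\dN_A$ and $\dZ_A$. We may therefore replace $A$ by the group generated by its $P$-conjugates. Now $C_G(A)_0$ inherits an action, and Lemma~\ref{linear}(2) applies. In $\SU(p)^k\rtimes P$ we have
\[
F_k^{-1}\,(1,x)\,F_k=\bigl(F_k^{-1}\alpha_x(F_k),\,x\bigr),
\]
and $j$ sends the right hand side to $\varphi_\iota(\rho(x))$. So $\rho$ and $\varphi_\iota\circ\rho$ are conjugate in $G$.

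Conversely, let $\rho$ and $\rho'$ be conjugate in $G$. They define two invariant tori for the same inner action. By Theorem~\ref{connect} we may assume that both factor through a Cayley subgroup $H$, and we may assume $k\ge1$. As maximal tori of $H$ are conjugate, we can write $H=C_G(A)_0$ with $A$ in the first torus. Choose $\iota$ as in Lemma~\ref{linear}. By \eqref{pullback}, the second torus comes from an invariant torus of $\tilde H$. This is given by a section $x\mapsto(c(x),x)$ of $M^k\rtimes P$ which becomes homotopic to the standard section in the $p$-completion of $B(\SU(p)^k\rtimes P)$, and $\rho'$ is $\dN$-conjugate to $\rho_c$.

By \cite{DZ}, the two sections are conjugate by an element $(g,y)$ of the Lie group $\SU(p)^k\rtimes P$. Here $y$ is central in $P$, so we may take $y=1$. Thus $c$ is a coboundary in $\SU(p)^k$, and Lemma~\ref{fourier} applies.

Finally, let $G=G'/C$ be arbitrary, as in the introduction. Pulling back $\dN'\to\dN$ along $\rho$ gives a finite $p$-group $P'$ and a lift $P'\to\dN'$. A homotopy between $B\rho$ and $B\rho'$ in $BG$ identifies the two pullbacks and makes the two lifts conjugate in $G'$. The lifts are then Cayley equivalent, and hence so are $\rho$ and $\rho'$. In the other direction, a Cayley transform of $\rho$ lifts to $\dN'$, so it becomes conjugate to $\rho$ after composition with $P'\to P$. This suffices, because $[BP,BG]\to[BP',BG]$ is injective by Miller's theorem and Zabrodsky's lemma \cite[\S7]{DW94}.
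\end{proof}

\begin{proof}[Proof of Cor.~\ref{construction}]
(1) The morphisms of the fusion system of $G$ are the injective homomorphisms $Q\to\dS$ which are conjugate in $G$ to the inclusion. The group $Q$ is an increasing union of finite groups $Q_n$. The groups $\pi_0C_G(Q_n)$ are finite, so their $\lim^1$ is trivial and conjugacy can be tested on the $Q_n$. By Theorem~\ref{main}, the fusion system is $\mathcal F(\D)$. By \cite[\S10]{BLO}, it is saturated and has a centric linking system whose $p$-completed nerve is $BG$. A saturated fusion system has a unique centric linking system \cite{LL}.

(2) The mod-$p$ cohomology of any subgroup of the locally finite group $\dN$ is detected on finite $p$-subgroups. By Theorem~\ref{main}, a class $x\in H^*(\dN;\F_p)$ is therefore invariant under all Cayley transforms if and only if $\rho^*x$ depends only on the $G$-conjugacy class of $\rho\colon P\to\dN$. Classes from $BG$ have this property. Conversely, it makes $x|_{\dS}$ stable under the fusion system. The stable elements theorem \cite[\S4]{Gonzalez} shows that $x|_{\dS}$ comes from a unique class on $BG$. This class restricts to $x$, since the index of $\dS$ in $\dN$ is prime to $p$.
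\end{proof}

\begin{example}
Let $G=G_2$ and $p=2$. An orthogonal pair of a long and a short root gives a frame $\iota\colon M^2\to\dN$ with kernel $\pm(1,1)$. The group $\Gamma$ is quaternion of order $8$, and
\[
E=\{\iota(x,\pm x)\mid x\in\Gamma\}\cong(\Z/2)^3.
\]
Conjugation in $\dN$ induces the stabilizer in $\GL(E)$ of the plane $E\cap\dT$. The Cayley transform $\varphi_\iota$ preserves $E$ and moves this plane. Together they generate $\GL_3(\F_2)$, the known Weyl group of the non-toral elementary abelian subgroup of $G_2$.
\end{example}

\section{The cohomology of flag varieties}

This section is independent of the previous two. Let $G$, $T$ and $Y$ be as in Theorem~\ref{bott}. Put $H=H^*(G;\F_p)\cong H^*(Y;\F_p)$, with augmentation $\epsilon$, and $R=H^*(BT;\F_p)$, with augmentation ideal $\m$.

The singular Cartan model of $Y$ is a differential graded $R$-algebra, natural in $Y$. It has cohomology $H^*(G/T;\F_p)$ and reduces to $C^*(Y;\F_p)$ modulo $\m$. As a differential $R$-module it is homotopy equivalent to the minimal Hirsch--Brown model
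\[
K=(R\otimes H,\delta),\qquad\delta K\subseteq\m K;
\]
see \cite[\S\S3.2--3.3]{AFP} and \cite[Cor.~B.2.4]{AP}. We transfer two structures to $K$. The product gives an $R$-linear chain map $\mu\colon K\otimes_RK\to K$ which reduces to the cup product modulo $\m$. For $a\in H_*(G;\F_p)$, pullback along $Y\times G\to Y$ followed by the slant product with a cycle representing $a$ gives an $R$-linear chain map $\tau_a\colon K\to K$. Its reduction $\bar\tau_a\colon H\to H$ satisfies $\epsilon\bar\tau_a=a$.

Let $I\subseteq\m$ be the ideal generated by the matrix entries of $\delta$. Choose minimal homogeneous generators $f_1,\dots,f_s$ of $I$ and write
\[
\delta=f_1\partial_1+\dots+f_s\partial_s,
\]
where $\partial_j$ is $R$-linear of odd degree $1-|f_j|$. Let $\bar\partial_j\colon H\to H$ be its reduction modulo $\m$.

\begin{lemma}\label{entries}
The $\bar\partial_j$ are derivations, and the functionals $\epsilon\bar\partial_j$ form a basis of the dual of the space of odd indecomposables of $H$. In particular $s=r$ and, after renumbering, $|f_j|=2n_j$. The sequence $f_1,\dots,f_r$ is regular.
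\end{lemma}

\begin{proof}
Modulo $\m I$, the differential is $\sum f_j\otimes\bar\partial_j\in(I/\m I)\otimes\operatorname{End}(H)$. Its entries span $I/\m I$, so the $\bar\partial_j$ are linearly independent. Reduce the equations saying that $\mu$ and $\tau_a$ are chain maps modulo $\m I$, and compare coefficients of $f_j$. This shows that $\bar\partial_j$ is a derivation and commutes with every $\bar\tau_a$ up to the Koszul sign.

An operator $\partial$ with the latter property is determined by $\epsilon\partial$, because
\[
a\circ\partial=\epsilon\bar\tau_a\partial=\pm\epsilon\partial\bar\tau_a\qquad\text{for all }a.
\]
Hence the $\epsilon\bar\partial_j$ are linearly independent. They have odd degree and vanish on decomposables, so $s\le r$.

The module $R/I$ has a finite free resolution, and $K$ has finite cohomology. So $K/IK$ has finite cohomology as well. But its differential is zero, and thus $R/I$ is finite. By Krull's height theorem $s\ge r$. Therefore $s=r$, and the $f_j$ are a system of parameters in the polynomial ring $R$.
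\end{proof}

As the $f_j$ are a regular sequence, the graded ring associated with the $I$-adic filtration of $R$ is $(R/I)[y_1,\dots,y_r]$. The differential $\delta$ raises the $I$-adic filtration of $K$ by one, and it induces
\begin{equation}\label{graded}
\sum_jy_j\partial_j\qquad\text{on}\qquad\F_p[y_1,\dots,y_r]\otimes K/IK.
\end{equation}
This operator has square zero. So the $\partial_j$ make $K/IK$ a module over an exterior algebra $\Lambda$ on $r$ generators.

\begin{lemma}\label{free}
The $\Lambda$-module $K/IK$ is free.
\end{lemma}

\begin{proof}
The quotients of its $\m$-adic filtration are sums of shifted copies of $H$, so it suffices to show that $H$ is free. We regard $\Lambda$ as a Hopf algebra with primitive generators. Then the multiplication of $H$ is $\Lambda$-linear. Choose homogeneous $x_1,\dots,x_r\in H$ dual to the functionals $\epsilon\bar\partial_j$. The Leibniz rule gives
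\[
\bar\partial_1\cdots\bar\partial_r(x_1\cdots x_r)=\pm1.
\]
So $x_1\cdots x_r$ generates a free submodule $\Lambda'\subseteq H$ containing $1$. The identity of $H$ factors as $H\to\Lambda'\otimes H\to H$, and $\Lambda'\otimes H$ is free. Thus $H$ is projective, and hence free.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{bott}]
By Lemma~\ref{free}, the complex \eqref{graded} is a sum of Koszul complexes on $y_1,\dots,y_r$. Its cohomology lies in filtration zero and equals the $\Lambda$-socle of $K/IK$. The $I$-adic filtration is finite in each degree, so its spectral sequence converges. We conclude that $K\to K/IK$ identifies $H^*(G/T;\F_p)$ with this socle. The annihilator of the unit is therefore $I$. The Poincar\'e series of the socle is that of $R/I\otimes H$ divided by $\prod(1+q^{2n_j-1})$, which is \eqref{poincare}.

By Borel's structure theorem \cite{Borel}, the algebra $H$ is a tensor product of monogenic algebras. A generator of even degree contributes a polynomial in $q^2$ to $P_G$. A generator of degree $2n_j-1$ has even height, so it contributes $1+q^{2n_j-1}$ times a polynomial in $q^2$. Hence \eqref{poincare} is a polynomial in $q^2$.

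Now let $G$ be a connected $p$-compact group of rank $r$, modeled as a topological group. Its maximal torus classifies a principal $G$-bundle over $B(S^1)^r$, whose total space has the mod-$p$ cohomology of the flag variety. The pullback $Y$ of this bundle to $E(S^1)^r$ is an action by left translations. It remains to count the odd generators. Browder \cite{Browder} showed that their number is the same on all pages of the Bockstein spectral sequence of an $H$-space with finite mod-$p$ cohomology. On the last page it is the number of generators of $H^*(G;\Z_p)\otimes\Q$, which is $r$ by \cite[Thm.~9.7]{DW94}.
\end{proof}

The question in \cite{BC} also speaks of generation in degree two, and this needs a qualification. By Theorem~\ref{bott}, the map $H^*(BT;\F_p)\to H^*(G/T;\F_p)$ is onto exactly when $\dim H=2^r$, that is, when $H^*(G;\Z_p)$ is torsion free. For $G_2$ at the prime $2$, the cohomology of the flag variety is not generated in degree two.

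\subsection*{Conclusion and questions}

The $p$-local structure of a connected $p$-compact group has two ingredients: the normalizer of a maximal torus, and one $p\times p$ matrix. The root datum says where that matrix is to be applied. Some natural problems remain.
\begin{itemize}
\item Can one show directly, for an abstract root datum $\D$, that $\mathcal F(\D)$ is saturated and that the loop space of its classifying space has finite cohomology? This would give a uniform proof of existence.
\item What are the relations among the Cayley transforms? An answer should produce the linking system explicitly, without an appeal to \cite{LL}.
\item Does the cohomology in Theorem~\ref{bott} remain even for torus actions which are not by left translations?
\end{itemize}

\begin{thebibliography}{99}

\bibitem{Aguade} J.~Aguad\'e, \emph{Constructing modular classifying spaces}, Israel J. Math. \textbf{66} (1989).

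\bibitem{AFP} C.~Allday, M.~Franz and V.~Puppe, \emph{Equivariant cohomology, syzygies and orbit structure}, Trans. Amer. Math. Soc. \textbf{366} (2014).

\bibitem{AP} C.~Allday and V.~Puppe, \emph{Cohomological methods in transformation groups}, Cambridge Univ. Press, 1993.

\bibitem{Andersen} K.~K.~S. Andersen, \emph{The normalizer splitting conjecture for $p$-compact groups}, Fund. Math. \textbf{161} (1999).

\bibitem{AG08} K.~K.~S. Andersen and J.~Grodal, \emph{Automorphisms of $p$-compact groups and their root data}, Geom. Topol. \textbf{12} (2008).

\bibitem{AG09} K.~K.~S. Andersen and J.~Grodal, \emph{The classification of $2$-compact groups}, J. Amer. Math. Soc. \textbf{22} (2009).

\bibitem{AGMV} K.~K.~S. Andersen, J.~Grodal, J.~M. M{\o}ller and A.~Viruel, \emph{The classification of $p$-compact groups for $p$ odd}, Ann. of Math. \textbf{167} (2008).

\bibitem{Aschbacher} M.~Aschbacher, \emph{A characterization of Chevalley groups over fields of odd order}, Ann. of Math. \textbf{106} (1977).

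\bibitem{AC} M.~Aschbacher and A.~Chermak, \emph{A group-theoretic approach to a family of $2$-local finite groups constructed by Levi and Oliver}, Ann. of Math. \textbf{171} (2010).

\bibitem{BC} T.~Bauer and N.~Castellana, \emph{Adjoint spaces and flag varieties of $p$-compact groups}, arXiv:math/0602418.

\bibitem{BCGLS} E.~Belmont, N.~Castellana, J.~Grbi\'c, K.~Lesh and M.~Strumila, \emph{Normalizer decompositions of $p$-local compact groups}, arXiv:2301.09259.

\bibitem{Borel} A.~Borel, \emph{Sur la cohomologie des espaces fibr\'es principaux et des espaces homog\`enes de groupes de Lie compacts}, Ann. of Math. \textbf{57} (1953).

\bibitem{BFM} A.~Borel, R.~Friedman and J.~W. Morgan, \emph{Almost commuting elements in compact Lie groups}, Mem. Amer. Math. Soc. \textbf{157} (2002).

\bibitem{Bott} R.~Bott, \emph{An application of the Morse theory to the topology of Lie-groups}, Bull. Soc. Math. France \textbf{84} (1956).

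\bibitem{BLO} C.~Broto, R.~Levi and B.~Oliver, \emph{Discrete models for the $p$-local homotopy theory of compact Lie groups and $p$-compact groups}, Geom. Topol. \textbf{11} (2007).

\bibitem{BV} C.~Broto and A.~Viruel, \emph{Projective unitary groups are totally $N$-determined $p$-compact groups}, Math. Proc. Cambridge Philos. Soc. \textbf{136} (2004).

\bibitem{Browder} W.~Browder, \emph{On differential Hopf algebras}, Trans. Amer. Math. Soc. \textbf{107} (1963).

\bibitem{DMW} W.~G. Dwyer, H.~R. Miller and C.~W. Wilkerson, \emph{The homotopic uniqueness of $BS^3$}, Lecture Notes in Math. \textbf{1298}, Springer, 1987.

\bibitem{DW91} W.~G. Dwyer and C.~W. Wilkerson, \emph{Smith theory and the functor $T$}, Comment. Math. Helv. \textbf{66} (1991).

\bibitem{DW94} W.~G. Dwyer and C.~W. Wilkerson, \emph{Homotopy fixed-point methods for Lie groups and finite loop spaces}, Ann. of Math. \textbf{139} (1994).

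\bibitem{DWcenter} W.~G. Dwyer and C.~W. Wilkerson, \emph{The center of a $p$-compact group}, Contemp. Math. \textbf{181} (1995).

\bibitem{DWsplit} W.~G. Dwyer and C.~W. Wilkerson, \emph{Product splittings for $p$-compact groups}, Fund. Math. \textbf{147} (1995).

\bibitem{DW05} W.~G. Dwyer and C.~W. Wilkerson, \emph{Normalizers of tori}, Geom. Topol. \textbf{9} (2005).

\bibitem{DW09} W.~G. Dwyer and C.~W. Wilkerson, \emph{The fundamental group of a $p$-compact group}, Bull. Lond. Math. Soc. \textbf{41} (2009).

\bibitem{DZ} W.~G. Dwyer and A.~Zabrodsky, \emph{Maps between classifying spaces}, Lecture Notes in Math. \textbf{1298}, Springer, 1987.

\bibitem{Gonzalez} A.~Gonz\'alez, \emph{Finite approximations of $p$-local compact groups}, Geom. Topol. \textbf{20} (2016).

\bibitem{Grodal} J.~Grodal, \emph{The classification of $p$-compact groups and homotopical group theory}, Proc. Int. Congress of Mathematicians, Hyderabad, 2010.

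\bibitem{Halperin} S.~Halperin, \emph{Finiteness in the minimal models of Sullivan}, Trans. Amer. Math. Soc. \textbf{230} (1977).

\bibitem{JMO} S.~Jackowski, J.~McClure and B.~Oliver, \emph{Self homotopy equivalences of classifying spaces of compact connected Lie groups}, Fund. Math. \textbf{147} (1995).

\bibitem{Kac} V.~G. Kac, \emph{Torsion in cohomology of compact Lie groups and Chow rings of reductive algebraic groups}, Invent. Math. \textbf{80} (1985).

\bibitem{Kostant} B.~Kostant, \emph{On the conjugacy of real Cartan subalgebras. I}, Proc. Nat. Acad. Sci. U.S.A. \textbf{41} (1955).

\bibitem{LL} R.~Levi and A.~Libman, \emph{Existence and uniqueness of classifying spaces for fusion systems over discrete $p$-toral groups}, J. Lond. Math. Soc. \textbf{91} (2015).

\bibitem{MN} J.~M. M{\o}ller and D.~Notbohm, \emph{Centers and finite coverings of finite loop spaces}, J. Reine Angew. Math. \textbf{456} (1994).

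\bibitem{OR} B.~Oliver and A.~Ruiz, \emph{Reduced fusion systems over $p$-groups with abelian subgroup of index $p$: III}, arXiv:1708.08710.

\bibitem{Springer} T.~A. Springer, \emph{Regular elements of finite reflection groups}, Invent. Math. \textbf{25} (1974).

\bibitem{Sugiura} M.~Sugiura, \emph{Conjugate classes of Cartan subalgebras in real semisimple Lie algebras}, J. Math. Soc. Japan \textbf{11} (1959).

\end{thebibliography}

\end{document}
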